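\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\kk}{\Bbbk}\newcommand{\toba}{\mathfrak B}\newcommand{\trid}{\triangleright}
\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbb A}\newcommand{\Sy}{\mathbb S}\newcommand{\W}{\mathcal W}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\PSL}{\mathrm{PSL}}\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SU}{\mathrm{SU}}\newcommand{\GU}{\mathrm{GU}}\newcommand{\PSU}{\mathrm{PSU}}\newcommand{\PGU}{\mathrm{PGU}}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\PSp}{\mathrm{PSp}}\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\id}{id}
\numberwithin{equation}{section}
\newtheorem{lema}{Lemma}[section]\newtheorem{theorem}[lema]{Theorem}
\newtheorem{prop}[lema]{Proposition}\newtheorem{cor}[lema]{Corollary}
\theoremstyle{remark}\newtheorem{obs}[lema]{Remark}

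\begin{document}
\title[Pointed Hopf algebras over simple groups]{Finite-dimensional pointed Hopf algebras over finite simple groups in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite non-abelian simple group and $\kk$ an algebraically closed field of any characteristic. We show that a Yetter--Drinfeld module over $\kk G$ with non-trivial coaction has an infinite-dimensional Nichols algebra. Consequently, every finite-dimensional pointed Hopf algebra with group $G$ is the smash product of a connected Hopf algebra and $\kk G$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}
Let $\kk$ be an algebraically closed field of characteristic $p\ge0$. We determine the structure of the finite-dimensional pointed Hopf algebras over $\kk$ whose group of group-like elements $G$ is simple and non-abelian. The problem turns into one on conjugacy classes as follows.

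\begin{enumerate}[leftmargin=*]
\item A finite-dimensional pointed Hopf algebra has an infinitesimal braiding $V=\bigoplus_{g\in G}V_g$. This is a Yetter--Drinfeld module whose Nichols algebra $\toba(V)$ is finite-dimensional.
\item The support $\{g:V_g\ne0\}$ is a union of conjugacy classes. Its elements other than $1$ record the non-trivial skew-primitive elements that are not primitive.
\item Say that a class \emph{collapses} if it is the support of no $V$ with $\dim\toba(V)<\infty$. The task is to show that every class other than $\{1\}$ collapses.
\end{enumerate}

For $\kk=\mathbb C$ this is a folklore conjecture, see \cite{ACG5}. It was proved for the alternating groups \cite{AFGV1}, most sporadic groups \cite{AFGV2}, the Suzuki and Ree groups \cite{CC}, several families in characteristic $2$ \cite{ACG5} and, recently, most Chevalley groups \cite{AC}. These proofs start from rack-theoretical criteria, which remain valid when $p>0$. The classes that escape the criteria are treated by arguments that need $p=0$: a vector with trivial self-braiding is not nilpotent, and one can reduce modulo a prime of one's choice, as in \cite{AHV}. Our main result has no restriction on $G$ or on $p$.

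\begin{theorem}\label{thm:main}
In every characteristic, every non-trivial conjugacy class of a finite non-abelian simple group collapses.
\end{theorem}

Thus the finite-dimensional Nichols algebras over $G$ are $\kk$ and, when $p>0$, the truncated symmetric algebras of $G$-modules.

\begin{theorem}\label{thm:hopf}
Let $\mathcal H$ be a finite-dimensional pointed Hopf algebra over $\kk$ whose group of group-like elements $G$ is simple and non-abelian. Then $\mathcal H\simeq R\#\kk G$, where $R$ is a connected Hopf algebra on which $G$ acts by Hopf algebra automorphisms. If $p=0$, then $\mathcal H=\kk G$. If $p>0$, then $\dim\mathcal H=p^m|G|$ for some $m$.
\end{theorem}

Conversely, every such $R\#\kk G$ is pointed with group $G$. Note that Theorem \ref{thm:main} concerns Yetter--Drinfeld modules over $G$, and not arbitrary rack cocycles.

The main tool is Proposition \ref{prop:key}. From $V$ and a subgroup $H$, which need not meet the support of $V$, it produces modules over $H$ whose Nichols algebras are subquotients of $\toba(V)$. They arise from generators of higher degree of left coideal subalgebras. Subquotients obtained from skew-derivations and coideal subalgebras are familiar in diagonal type \cite{H,AAH}, and coideal subalgebras over groups that are not generated in degree one were studied in \cite{HSc}. A second tool, Lemma \ref{lem:ds}, is modelled on the Duflo--Serganova functor \cite{DS}. The closest earlier idea is in \cite{A+}, where a semisimplification functor in characteristic $3$ yields modules over a centraliser and settles the transpositions of $\Sy_6$ in characteristic $0$. We use the classification of the finite simple groups and the known lists of classes of type C, D and F. For the sporadic groups those lists rest on computer calculations.

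Section \ref{sec:prelim} fixes the notation and Section \ref{sec:sub} contains the general criteria. We apply them to some basic classes in Sections \ref{sec:small} and \ref{sec:large}. Section \ref{sec:lie} reduces the groups of Lie type to these classes. The remaining groups and the two theorems are dealt with in Section \ref{sec:end}.

\section{Notation and Preliminaries}\label{sec:prelim}
All groups are finite and all Yetter--Drinfeld modules are finite-dimensional. We refer to \cite{HS} for Nichols algebras, to \cite{MT} for groups of Lie type and to \cite{Atlas} for individual groups. For $\ep=\pm1$, $\GL_n^\ep(q)$ denotes $\GL_n(q)$ or $\GU_n(q)$.

\subsection{Racks}
Write $x\trid y=xyx^{-1}$, and $x^H$ for the $H$-class of $x$. A \emph{rack} is a subset $X$ of a group closed under $\trid$. It is \emph{connected} if it is a single class of $\langle X\rangle$; it then has one or at least three elements. A rack is of type
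\begin{itemize}[leftmargin=*]
\item C, if it contains two distinct classes of a group $H$ that together generate $H$, do not commute, and either both have size $>2$ or one has size $>4$;
\item D, if it contains $r,s$ that are not conjugate in $\langle r,s\rangle$, with $(rs)^2\ne(sr)^2$;
\item F, if it contains four elements, no two of which commute or are conjugate in the group generated by all four.
\end{itemize}
A rack that contains or maps onto such a rack is of the same type \cite{ACG3}. The braid group acts on words in $X$ by $c_i:(w_i,w_{i+1})\mapsto(w_i\trid w_{i+1},w_i)$. The orbits are the \emph{Hurwitz orbits}.

\subsection{Nichols algebras}
We call $V$ \emph{finite} if $\dim\toba(V)<\infty$. A \emph{section} of $V$ is a direct sum of some of the factors of a filtration by Yetter--Drinfeld submodules. Sections of a finite module are finite, and so is $V_Y=\bigoplus_{y\in Y}V_y$ for a subrack $Y$ of the support. A rack $Y$ \emph{collapses} if no module over $\langle Y\rangle$ with support $Y$ is finite. This property passes to racks containing $Y$.

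The braiding is $c(v\otimes v')=g\cdot v'\otimes v$ for $v\in V_g$. For a word $w$ put $V_w=V_{w_1}\otimes\dots\otimes V_{w_n}$, and for a set of words put $V_\W=\bigoplus_{w\in\W}V_w$. We identify $\toba^n(V)$ with the image of the quantum symmetriser $\Omega_n$ in $V^{\otimes n}$. The product is then the shuffle product and $\Delta$ is deconcatenation. If $V$ is simple, every $x$ in the support acts on $V_x$ by the same scalar $\kappa$. On words with product $h$ we then have
\begin{equation}\label{eq:twist}
c^2=\kappa^{-2}h\quad(n=2),\qquad \theta:=(c_1c_2)^3=\kappa^{-3}h\quad(n=3).
\end{equation}

\subsection{Known criteria}
The following facts hold in every characteristic.

\begin{theorem}\label{thm:weyl}
Let $M_1,\dots,M_n$ be simple modules over a group $H$ generated by their supports, with $\bigoplus M_i$ finite. Let $\Gamma$ be the graph joining $i\neq j$ when $c^2\ne\id$ on $M_i\otimes M_j$; this is so if the supports do not commute.
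\begin{enumerate}[label=\rm(\roman*),leftmargin=*]
\item If $H$ is non-abelian, $n=2$ and $\Gamma$ is connected, then $\min\dim M_i\le2$ and $\max\dim M_i\le4$.
\item If $H$ is non-abelian and $\Gamma$ is connected, then $\Gamma$ is a tree.
\item $\Gamma$ contains no complete graph on four vertices.
\item Let the $M_i$ be lines with braiding matrix $(q_{ij})$. If $q_{ii}\ne1$ and $q_{ij}q_{ji}=q_{ii}^{a_{ij}}$ with $-\operatorname{ord}q_{ii}<a_{ij}\le0$ for all $i\neq j$, then $\Gamma$ has no cycle and $a_{ij}a_{ji}\le3$.
\end{enumerate}
\end{theorem}

Parts (i) and (ii) are read off from the classifications in \cite{HV1} and \cite{HV2}. Parts (iii) and (iv) come from the finiteness of the Weyl groupoid \cite[Chapters 14, 15]{HS}. For (iii) one uses \cite{CH}, as in \cite[Theorem 2.8]{ACG1}.

By (i) and (iii), racks of type C or F collapse. Type D implies type C, because $(rs)^2=(sr)^2$ whenever $s$ has at most two conjugates in $\langle r,s\rangle$.

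\begin{lema}\label{lem:link}
Let $M\oplus N$ be finite, $Z\subseteq\supp M$ a connected subrack with $|Z|\ge3$, and $t\in\supp N$.
\begin{enumerate}[label=\rm(\alph*),leftmargin=*]
\item If $t$ does not commute with $Z$, then $|Z|\le4$ and $t$ has only two conjugates in $\langle Z,t\rangle$.
\item If $|Z|\ge5$, there is a scalar $\omega$ by which every $z\in Z$ acts on every composition factor of the $\langle Z,t\rangle$-module $N_t$, and $\omega^{-1}$ is the only eigenvalue of $t$ on $M_Z$. In particular the derived group $\langle Z\rangle'$ acts unipotently on $N$.
\end{enumerate}
\end{lema}
\begin{proof}
Apply Theorem \ref{thm:weyl}(i) to simple sections over $\langle Z,t\rangle$. In (b), $t$ commutes with $Z$ by (a). So $c^2$, which is $t\otimes z$ on $M_z\otimes N_t$, is the identity on every pair of simple sections.
\end{proof}

\begin{lema}\label{lem:C}
Let $x\ne x'$ be commuting elements that normalise a group $U$ and generate the same non-trivial group of automorphisms of $U$, of order prime to $|U|$. Then $x^U\cup x'^U$ is of type C.
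\end{lema}
\begin{proof}
By coprime action we may assume $U=[U,x]$. Then $x^U$ and $x'^U$ are connected, of size at least $3$. They generate $\langle x,x'\rangle U$ and do not commute. They are distinct because, again by coprime action, $x$ commutes with no other element of $x^U$.
\end{proof}

For instance, a real class of elements of order $3$ that meets a subgroup $\A_4$ is of type C.

\section{Nichols algebras over subgroups}\label{sec:sub}
In this section $V$ is a finite module over a group $G$, $X=\supp V$ and $B=\toba(V)$. For a functional $\phi$ on $B$ that is homogeneous of $G$-degree $h$, put $\partial_\phi=(\id\otimes\phi)\Delta$. When $\phi\in V^*$, the operator $D=\partial_\phi$ satisfies
\begin{equation}\label{eq:leib}
D(ab)=aD(b)+D(a)(h\cdot b).
\end{equation}

\subsection{Generators of coideal subalgebras}
\begin{lema}\label{lem:der}
Let $R$ be a finite-dimensional connected graded $H$-module algebra, generated by a Yetter--Drinfeld module $\widetilde E\subseteq R^+$. Let $\pi:\widetilde E\to E$ be an epimorphism. Suppose that for all $h\in H$ and $\phi\in E_h^*$ some operator $D$ on $R$ satisfies \eqref{eq:leib} and $D|_{\widetilde E}=\phi\pi$. Then $\dim\toba(E)\le\dim R$.
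\end{lema}
\begin{proof}
The image in $T(E)$ of the kernel of $T(\widetilde E)\to R$ lies in $T(E)^+$ and is stable under all the skew-derivations of $T(E)$. Hence it vanishes in $\toba(E)$.
\end{proof}

Fix $H\le G$ and an $H$-stable subset $A\subseteq X$. Let $K\subseteq B$ consist of the elements having no component $V_w$ with last letter in $A$. A word $w$ of length $n\ge2$ is \emph{admissible} if
\[
w_1\cdots w_n\in H,\qquad w_n\notin A,\qquad w_j\in A\ \text{ and }\ (w_1\cdots w_{j-1})\trid w_j\in A\ \text{ for all }j<n.
\]

\begin{prop}\label{prop:key}
Let $\W$ be an $H$-stable set of admissible words of length $n$, and $\pi$ the projection onto $V_\W$. Let $\widetilde E\subseteq K\cap\toba^n(V)$ be a Yetter--Drinfeld module over $H$. Then $\pi(\widetilde E)$ is finite. So is $\pi(\widetilde E)\oplus V_Z$, for any $H$-stable $Z\subseteq (X\cap H)\setminus A$ such that no component of $\widetilde E$ ends in $Z$.
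\end{prop}
\begin{proof}
In a shuffle of two words $u,u'$, the letters of $u$ are unchanged, and each letter of $u'$ is conjugated by the letters of $u$ that end up to its right. So $K$ is a subalgebra, and clearly $\Delta(K)\subseteq B\otimes K$.

Suppose that an admissible word $w$, with product $h$, is a shuffle of non-empty words $u,u'$. Their last letters occupy two positions, one of which is some $j<n$. The letter in question is then $w_j$ or
\[(w_{j+1}\cdots w_n)^{-1}\trid w_j=h^{-1}\trid\big((w_1\cdots w_{j-1})\trid w_j\big),\]
and both lie in $A$. Therefore $\pi(K^+K^+)=0$.

Let $\phi$ be a homogeneous functional that factors through $\pi$, and let $a,b\in K$. In $\partial_\phi(ab)$ only those terms survive in which the right tensor factor of $\Delta(a)$ or of $\Delta(b)$ is a scalar. Thus $\partial_\phi$ satisfies \eqref{eq:leib} on $K$. It equals $\phi$ on $\widetilde E$ and kills $V_Z$. The skew-derivations given by $V_Z^*$ kill $\widetilde E$. Now apply Lemma \ref{lem:der} to the algebra generated by $\widetilde E\oplus V_Z$.
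\end{proof}

For modules $M,N$ put $[M,N]=(1-c^2)(M\otimes N)$.

\begin{cor}\label{cor:pair}
\begin{enumerate}[label=\rm(\alph*),leftmargin=*]
\item Let $\W$ be an $H$-stable set of pairs $(y,x)$ with $y\in A$, $x\in X\setminus A$ and $yx\in H$. Then $(1-c^2)V_\W$ is finite.
\item If $M\oplus N\oplus N'$ is finite and $M\ne0$, then $[M,N]\oplus N'$ is finite, with a Nichols algebra of smaller dimension.
\end{enumerate}
\end{cor}
\begin{proof}
We have $1-c^2=\Omega_2(1-c)$, and $c^2$ acts on pairs as conjugation by their product. This gives (a). For (b), make the three supports disjoint by shifting the degrees by elements of an extra abelian factor that acts trivially. Then take $A=\supp M$ and $Z=\supp N'$.
\end{proof}

\begin{cor}\label{cor:triple}
Let $S\subseteq X\setminus A$ be $H$-stable. Let $\W$ be a set of triples $(y,y',x)$, stable under $H$ and $c_1$, such that
\[y,y'\in A,\qquad x\in S,\qquad yy'x\in H,\qquad y\trid x,\ y'\trid x\notin A\cup S.\]
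Then $E=(1+c_1)(1+c_1^{-1}\theta)V_\W$ is finite. So is $E\oplus V_Z$, if $Z\subseteq (X\cap H)\setminus(A\cup S)$ is $H$-stable and contains none of the elements $y'\trid x$.
\end{cor}
\begin{proof}
The words of $\W$ are admissible. Since $\Omega_3=(1+c_1)(1+c_2+c_2c_1)$ and $\theta=(c_1c_2^2)^2$, the braid relation gives
\begin{align*}
\Omega_3(1-c_2c_1)(1-c_2)&=(1+c_1)(1-c_2^2c_1)(1-c_2^2)\\
&=(1+c_1)(1+c_1^{-1}\theta)-(1+c_1)c_2^2(1+c_1).
\end{align*}
The first term maps $V_\W$ into itself. The second maps it to words ending in some $y'\trid x$. Apply Proposition \ref{prop:key} to the image of $V_\W$ under this operator.
\end{proof}

\begin{obs}\label{obs:triple}
We mostly take $V$ simple and $\W$ generated by one triple $(y,y',x)$ in which $y\neq y'$ commute. Let $h=yy'x$. If $h$ does not commute with $x$, then $E_h\ne0$, as the component of the triple itself shows. If the $C_H(h)$-orbit $O$ of the triple does not contain $(y',y,x)$, then by \eqref{eq:twist} the projection of $E_h$ to $V_O$ contains $(1+\kappa^{-3}h)V_O$.
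\end{obs}

The \emph{permutation module} of a rack has a basis $(v_y)$ with $g\cdot v_y=v_{g\trid y}$.

\begin{cor}\label{cor:odd}
Let $p\ne2$. Consider triples with $y,y'\in A$ commuting, possibly equal, $x\in X\setminus A$ and $h=yy'x\in H$, such that the Hurwitz orbits of $(y,x)$ and $(y',x)$ have odd length. Suppose that for each triple there are vectors $v_y,v_{y'},v_x$ from the basis of a permutation submodule of $V$ over $\langle y,y',x\rangle$. Then the elements
\[(1-h)(1+c_1)\,v_y\otimes v_{y'}\otimes v_x\]
generate a finite module over $H$.
\end{cor}
\begin{proof}
The element $f=(1+c_1)v_y\otimes v_{y'}\otimes v_x$ lies in the images of $1+c_1$ and $1+c_2$, because $c_2$ permutes the relevant basis vectors in cycles of odd length. Put $\delta=c_1c_2c_1$. Whenever $f'=(1+c_1)a=(1+c_2)b$, we have $\Omega_3(a+b-f')=(1-\delta)f'$. Conjugation by $\delta$ swaps $c_1$ and $c_2$, so we may take $f'=(1+\delta)f$. Hence $(1-h)f=(1-\delta^2)f\in B$. All its components are admissible, and Proposition \ref{prop:key} applies.
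\end{proof}

\begin{lema}\label{lem:inv}
Let $p\ne2$ and let $V$ be simple, supported on involutions. Suppose that $xy_0$ has odd order $>1$, where $x,y_0\in X$, and that $xy$ has odd order for at least three $y\in X\setminus\langle x,y_0\rangle$. Then $\kappa=-1$.
\end{lema}
\begin{proof}
Assume $\kappa=1$. Take $H=\langle x,y_0\rangle$ and $A=X\setminus H$. A vector $v_x$ generates a permutation module over each of the dihedral groups $\langle x,y\rangle$. Corollary \ref{cor:odd}, applied to the triples $(y,y,x)$, gives a finite $E$ with $\dim E_x\ge2$. As $C_H(x)$ is abelian, $E$ has two composition factors with support $x^H$. This contradicts Lemma \ref{lem:link}(a).
\end{proof}

\subsection{Cyclic subgroups}
Put $e=3$ if $p=2$ and $e=2$ otherwise. An \emph{$n$-block} is a $\kk[h]$-module $\kk[h]/(f)$, where $f=(h^n-\nu^n)/(h-\nu)$ and $\nu\ne0$. If $M$ is the direct sum of $n$ non-zero subspaces permuted cyclically by $h$, then $(h-\lambda)M$ has an $n$-block as a section, for every scalar $\lambda$.

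\begin{lema}\label{lem:cyc}
Let $E$ be a finite module over a group $H$, and let $h\in H$.
\begin{enumerate}[label=\rm(\alph*),leftmargin=*]
\item Counted with multiplicity, $h$ has at most six eigenvalues $\ne\pm1$ on $E_h$, and none of them occurs three times. If $p\neq5$, the four primitive fifth roots of $1$ do not all occur.
\item If $h$ is real in $H$, then all its eigenvalues on $E_h$ are $\pm1$.
\item No section of the $\kk[h]$-module $E_h$ is a sum of four Jordan blocks of size $e$.
\item Suppose that a section of $E_h$ is a sum of $n_i$-blocks with all $n_i\ge3$. Then $\sum n_i\le36$, no four of the blocks are isomorphic, and no $n_i$ is odd and $\ge9$.
\end{enumerate}
\end{lema}
\begin{proof}
(a) Lines with eigenvalues $\lambda,\mu$ are joined unless $\lambda\mu=1$. Among seven eigenvalues $\ne\pm1$, four are pairwise joined, against Theorem \ref{thm:weyl}(iii). The other two cases give cycles, against Theorem \ref{thm:weyl}(iv).

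(b) An eigenvalue $\lambda\ne\pm1$ gives lines in degrees $h$ and $h^{-1}$ with $q_{11}=q_{22}=\lambda$ and $q_{12}q_{21}=\lambda^{-2}$. Then $a_{12}=a_{21}=-2$, which is impossible.

(c) Take a finite sum $J_1\oplus\dots\oplus J_4$ of such blocks, over any cyclic group, whose Nichols algebra has the least possible dimension. Let $h$ act on $J_i$ as a scalar times $u_i=1+s_i$. We identify tensor products of the $J_i$ with truncated polynomial rings in the $s_i$.

Let $p\neq2$. We compute a little more generally. Suppose that the degrees of $J_1$ and $J_2$ act as $h^i$ and $h^j$, up to scalars. Then $1-c^2$ is multiplication by a unit or by $1-u_1^ju_2^i$. Since
\begin{equation}\label{eq:jordan}
(u_1u_2-1)(u_1^ju_2^i-1)=(i+j)s_1s_2,
\end{equation}
$h^{i+j}$ is not semisimple on $[J_1,J_2]$ when $i+j\ne0$ in $\kk$. Taking $i=j=1$, we see that $[J_1\oplus J_2,J_3\oplus J_4]$ contains four Jordan blocks of size $2$ for its degree $h^2$. By Corollary \ref{cor:pair}(b), this contradicts minimality.

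Let $p=2$. Then $[[J_1,J_3],J_4]$ has degree $h^3$ and contains the ideal generated by $f=(1+u_1u_3)(1+u_1u_3u_4^2)$. Put $N=1+u_1u_3u_4$, so that $N^4=0$. The lowest term of $N^2f$ is $g=(s_1^2+s_3^2)s_4^2$, and $g,s_1g,s_3g,s_1^2g$ are independent. So $N^2$ has rank at least $4$ on this ideal, and $h^3$ has at least two Jordan blocks of size $\ge3$. Now $[[J_1\oplus J_2,J_3],J_4]$ contradicts minimality.

(d) Call a \emph{piece} either a line with eigenvalue $\ne\pm1$, or a Jordan block of size $e$ with eigenvalue $\pm1$. By (a) and (c), a section has at most nine pieces, and no four are isomorphic. An $n$-block is filtered by pieces apart from at most two dimensions, and these pieces are lines if $p\nmid n$. So it has at least $n/4$ pieces when $n\ge12$, or when $n\ge4$ and $p\nmid n$. The same holds by inspection for the other $n\ge3$. Finally let $n\ge9$ be odd. If $n$ is a power of $p$, the block is a Jordan block of size $\ge8$. Otherwise it has at least seven eigenvalues $\ne\pm1$.
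\end{proof}

\subsection{Large classes}
\begin{lema}\label{lem:count}
Let $X$ be a connected rack of size $d$ that maps injectively to $\overline G=\langle X\rangle/Z(\langle X\rangle)$. Let $C$ be the centraliser in $\overline G$ of some $x\in X$, and put $t=|\{g\in\overline G\setminus C: g^2\in C\}|$. Let $\gamma\ge|C|$ be such that $|X\cdot X|\le\gamma d$. If $d>73\gamma+2t$, then $X$ collapses.
\end{lema}
\begin{proof}
Let $V$ be simple and finite with support $X$. For $y\in X$ let $m$ be the length of the Hurwitz orbit of $(y,x)$, and put $h=yx$. If $m\le2$, then $y\in C$. If $m=2k+1\ge3$, then $g=h^ky$ swaps $x$ and $y$ by conjugation. So $g$ is counted by $t$, and it determines $y$. If $m=4$, then $h$ is counted by $t$, and it determines $y$.

Now fix $h$ and consider all Hurwitz orbits with product $h$ and even length $2n_i\ge6$. A pair with product $h$ is determined by either letter. So different orbits have disjoint sets of letters, and the letters of each orbit form two $\langle h\rangle$-orbits of size $n_i$. Let $A$ contain exactly one of the two for each $i$. Corollary \ref{cor:pair}(a) and Lemma \ref{lem:cyc}(d) give $\sum2n_i\le72$. Counting all pairs, we get $d^2\le d(\gamma+2t)+72\gamma d$, a contradiction.
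\end{proof}

\begin{obs}\label{obs:count}
Let $k$ be an upper bound for the number of classes of $\overline G$.
\begin{enumerate}[label=\rm(\alph*),leftmargin=*]
\item The Frobenius--Schur formula and the Cauchy--Schwarz inequality give $t\le|C|\sum_\chi\langle\chi|_C,1\rangle\le|C|\sqrt{kd}$. Hence a class of a simple group $G$ collapses if $|G|\ge9\gamma^3k$ for some $\gamma\ge\max(|C|,5)$.
\item If all non-trivial elements of $C$ have centralisers of odd order, then $t$ is the number of involutions. This number is at most $\sqrt{k|\overline G|}$.
\end{enumerate}
\end{obs}

\section{Some basic classes}\label{sec:small}
From now on, to prove that a class $X$ collapses, we assume that $V$ is a finite simple module with support $X$ and derive a contradiction.

An element of a group of Lie type is \emph{elliptic} if it lies in no proper parabolic subgroup. We say that $x$ \emph{induces} $\bar x\in\PGL_n^\ep(q)$ if $x$ normalises a central quotient $L$ of $\SL_n^\ep(q)$ and acts on it as $\bar x$. In that situation we put $X=x^L$. Types C and D can be checked on the image of $X$ in $\PGL_n^\ep(q)$.

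\subsection{Rank one}
\begin{lema}\label{lem:pgl2}
Let $x$ induce $\bar x\in\PGL_2(q)$. Then $X$ collapses in the following cases:
\begin{enumerate}[label=\rm(\alph*),leftmargin=*]
\item $q\ge5$ is odd and $\bar x$ is elliptic of order $>2$;
\item $q\ge8$ is even and $\bar x$ is elliptic;
\item $q\ge7$ is odd and $\bar x$ is an involution of $\PSL_2(q)$.
\end{enumerate}
\end{lema}
\begin{proof}
(a) Identify $X$ with the set of all matrices having a given trace and determinant $\delta$. Their lower left entries are non-zero. Let $A$ consist of those for which this entry is a non-square, and let $H\le\langle X\rangle$ be the preimage of the upper triangular subgroup of $\PSL_2(q)$.

Fix $y\in A$ and $\lambda\ne\pm1$ with $-\lambda$ a non-square. For a suitable $\beta$, the matrix $h=\delta\left(\begin{smallmatrix}\lambda&\beta\\0&\lambda^{-1}\end{smallmatrix}\right)$ satisfies $y^{-1}h\in X$. The lower left entry of $y^{-1}h$ is $-\lambda$ times that of $y$, so $y^{-1}h\notin A$. There are at least two choices of $\lambda$, and they give pairs in different $H$-orbits. By Corollary \ref{cor:pair}(a) we get a finite module $M\oplus N$ with $h_1\in\supp M$ and $h_2\in\supp N$. Let $U$ be the upper unitriangular subgroup of $L$. The rack $h_1^U$ is connected of size $q$ and does not commute with $h_2$. This contradicts Lemma \ref{lem:link}(a).

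(b) Write $x=ab$, where $b\in L$ and $a$ centralises $L$. Put $T=C_L(b)$ and $s=(\tr b)^2$, and let $n$ be the order of $b$. Choose $\tau\notin\{0,1,s,s+1\}$. By \cite[Theorem 1]{Mac} there is $y\in b^L$ with $\tr(by)=\tau$. The trace identities give
\[\tr(by^{-1})=\tau+s,\qquad \tr\big(b(y^{\pm1}\trid b)\big)=\tau(\tau+s)+s\notin\{\tau,\tau+s\},\]
and $y\notin N_L(T)$. So Corollary \ref{cor:triple} applies to $(ay,ay^{-1},x)$, with
\[H=\langle a\rangle N_L(T),\quad S=\{ab^{\pm1}\},\quad A=\{az\in X:\tr(bz)\in\{\tau,\tau+s\}\}.\]
By Remark \ref{obs:triple} we obtain $(q+1)/n$ isomorphic $n$-blocks in degree $h=a^3b$. Lemma \ref{lem:cyc} excludes this unless $q=8$ and $n=p=3$.

In that case there is a section $J^{\oplus3}\oplus J'^{\oplus3}$, in degrees $h$ and $h'=a^3b^{-1}$, where $b$ acts on $J$ and $J'$ as a Jordan block of size $2$. By Corollary \ref{cor:pair}(b), $[[J^{\oplus2},J],J'^{\oplus3}]$ is finite. Apply \eqref{eq:jordan} with $(i,j)=(1,1)$ and then $(2,-1)$. We find six Jordan blocks of size $2$ in degree $h^2h'$, against Lemma \ref{lem:cyc}(c).

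(c) For $q\ge11$ two involutions have a product of even order $\ge6$, which gives type D. For $q=7,9$ the two classes of involutions of a subgroup $\Sy_4$ give type C.
\end{proof}

\begin{lema}\label{lem:rank1inv}
The class of involutions collapses in $\SL_2(q)$, $q\ge4$ even, and in ${}^2B_2(q)$, $q\ge8$.
\end{lema}
\begin{proof}
In the usual doubly transitive action each involution fixes exactly one point. The involutions fixing a point $\infty$, together with $1$, form an elementary abelian group $Z$ of order $q$, semiregular on the other points. A torus permutes them regularly. Involutions with different fixed points have a product of odd order.

Let $p\neq2$. Then $\kappa=-1$ by Lemma \ref{lem:inv}, and we argue with abelian subracks as in \cite{CC}. Translating a $Z$-stable line by the torus gives $q-1$ lines with $q_{ii}=-1$ and $q_{ij}=\pm1$. The product of the elements of $Z$ is $1$, so $\prod_{i,j}q_{ij}=1$ and $\Gamma$ has an edge. A regular graph of odd order with an edge has a cycle. This contradicts Theorem \ref{thm:weyl}(iv).

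Let $p=2$. Choose involutions $t\in Z$ and $x$ such that $h=tx$ has order $q-1$. Let $H=\langle t,x\rangle$, and let $0$ be the fixed point of $x$. The orbit $H\cdot\infty$ contains $0$ and has $q-1$ points. So some $y\in Z$ moves $0$ outside this orbit, and then so does $y'=yt$. Thus Corollary \ref{cor:triple} applies to $(y,y',x)$, with $A=y^H\cup y'^H$ and $S=x^H$. By Remark \ref{obs:triple}, $h$ has an eigenvalue of order $q-1$ on $E_h$. Since $t$ inverts $h$, this contradicts Lemma \ref{lem:cyc}(b).
\end{proof}

\begin{lema}\label{lem:sl3}
Let $x$ induce an elliptic element of $\SL_3(2)$ or $\SL_3(3)$. Then $X$ collapses.
\end{lema}
\begin{proof}
Identify $X$ with a class of matrices. Let $H$ be the preimage in $\langle X\rangle$ of the upper triangular group, and let $A$ consist of the matrices with non-zero $(3,1)$ entry. Let $x_0$ and $y^{-1}$ be the companion matrices of $\bar x$ and $\bar x^{-1}$. Then $y\in A$. For $\delta$ diagonal we have $\delta\trid x_0\notin A$, and $y(\delta\trid x_0)$ is upper triangular. Its diagonal is arbitrary, subject to having determinant $1$. Let $E$ be the module given by Corollary \ref{cor:pair}(a) for all admissible pairs.

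For $q=3$, a subrack of $\supp E$ maps onto the six reflections of a dihedral quotient of $H$ of order $12$. So $\supp E$ is of type D.

For $q=2$, the product $h=yx_0$ has matrix $1+e_{13}+e_{23}$. Transposition in the antidiagonal, followed by a Hurwitz move, gives an admissible pair whose product $h'$ has matrix $1+e_{12}+e_{13}$. The centralisers of $h$ and $h'$ in $H$ are abelian, and their orbits on pairs have size $4$. So $E$ has two composition factors with support $h^H$ and two with support $h'^H$. These form a $4$-cycle, against Theorem \ref{thm:weyl}(ii).
\end{proof}

\begin{lema}\label{lem:unip}
The non-trivial unipotent classes of $\PSL_2(q)$, $q\ge5$ odd, collapse.
\end{lema}
\begin{proof}
The two classes are swapped by an automorphism. The case $q=7$ is Lemma \ref{lem:sl3}. For $q=9$ the classes are real and meet $\A_4$.

Represent the elements of $X$ by matrices of trace $2$. For non-zero squares $a,b$ put
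\[x=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right),\quad y=\left(\begin{smallmatrix}1&0\\-a&1\end{smallmatrix}\right),\quad y'=\left(\begin{smallmatrix}1&0\\-b&1\end{smallmatrix}\right),\quad h=yy'x,\quad\sigma=a+b.\]
The function $\mu(z)=\tr(z^{-1}h)-\tr h$ on $X$ is invariant under $h$, and it changes sign under any element inverting $h$. We have $\tr h=2-\sigma$ and
\[\mu(x)=\sigma,\quad\mu(y)=a,\quad\mu(y')=b,\quad\mu(y\trid x)=\mu(y'\trid x)=\sigma-ab.\]
If $1,a,b$ are distinct, then Corollary \ref{cor:triple} applies with $H=\langle h\rangle$, $A=\mu^{-1}\{a,b\}$ and $S=\mu^{-1}(\sigma)$. It gives an $n$-block, where $n$ is the order of $h$ in $\PSL_2(q)$.

\emph{Case $q\ge19$.} Every $\sigma\ne0$ is a sum of two non-zero squares in at least four ordered ways. At most three of these have $a=b$ or $1\in\{a,b\}$. So we can arrange that $n$ is the odd one of the numbers $(q\pm1)/2$. This contradicts Lemma \ref{lem:cyc}(d).

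\emph{Case $q=13,17$.} Take $a=4=-b$. Then $n=q$, and the same lemma applies.

\emph{Case $q=11$.} Here $\kappa^{11}=1$. If $p\ne5$, take $(a,b)=(4,5)$. Then $n=5$ and all primitive fifth roots of $1$ occur, against Lemma \ref{lem:cyc}(a). If $p=5$, take $(a,b)=(3,9)$, so that $n=3$. The sets $\{\pm3,\pm9\}$, $\{\pm\sigma\}=\{\pm1\}$ and $\{\pm(\sigma-ab)\}=\{\pm7\}$ are disjoint. So we may enlarge $H$ by an element inverting $h$, and Lemma \ref{lem:cyc}(b) gives a contradiction.

\emph{Case $q=5$.} The class is real, so $\kappa=1$ by Lemma \ref{lem:cyc}(b), and $V$ is the permutation module. Write $T_v$ for the transvection $w\mapsto w+\det(v,w)v$. Then $x=T_{(1,0)}$ and $x^{-1}=T_{(2,0)}$. Put $y_i=T_{(i,1)}$. One computes
\[x\trid y_i=y_{i+1},\quad y_i\trid y_{i+2}=y_{i+3},\quad y_iy_{i+2}=x,\quad y_0\trid x^{-1}=T_{(2,3)}.\]

If $p\ne5$, apply Corollary \ref{cor:triple} to the five triples $(y_i,y_{i+2},x^{-1})$, with $H=\langle x\rangle$, $A=\{y_i\}$, $S=\{x^{-1}\}$ and $Z=\{x\}$. On these triples $\theta=1$ and $c_1=x^3$. So $E$ has degree $1$, and all primitive fifth roots of $1$ are eigenvalues of $x$ on $E$. The finite module $[V_x,E]$ has degree $x$ and the same eigenvalues, against Lemma \ref{lem:cyc}(a).

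If $p=5$, take $a=b=4$. The pair $(y,x)$ is conjugate to $(y_0,y_2)$, whose Hurwitz orbit has length $5$. The element $h$ has order $3$, and $\mu(x)=3\neq\pm4$. Apply Corollary \ref{cor:odd} with $H$ the normaliser of $\langle h\rangle$ and $A=\mu^{-1}\{\pm4\}$. We get an eigenvalue of order $3$, against Lemma \ref{lem:cyc}(b).
\end{proof}

\subsection{Linear and unitary groups}
\begin{lema}\label{lem:mono}
Let $b\ge3$ divide $q-\ep$. Let $x$ induce the image of a monomial matrix $m\in\GL_b^\ep(q)$ whose permutation is a $b$-cycle, and write $m^b=\eta$. If $b=3$, assume that $3$ divides the order of $\eta$. Then $X$ is of type D.
\end{lema}
\begin{proof}
All such matrices with the same $\eta$ are conjugate under $\SL_b^\ep(q)$. Choose one of them, $m'$, with the inverse permutation, as follows. If $b=3$, let $mm'=\diag(\eta^2,1,1)$. If $b\ge4$, let $mm'=\diag(\zeta,\zeta^{-1}\eta^2,1,\dots,1)$, where $\zeta$ has order $b$. Then $(mm')^2$ is not scalar and has two equal entries that are consecutive in the cycle. So it does not commute with $m$ modulo scalars. The permutations show that $m$ and $m'$ are not conjugate in $\langle m,m'\rangle$ modulo scalars.
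\end{proof}

\begin{lema}\label{lem:cox}
Let $\ell$ be an odd prime and let $x$ induce the image $\bar x$ of an irreducible element of $\GL_\ell^\ep(q)$. Then $X$ collapses.
\end{lema}
\begin{proof}
If $\bar x$ has order $\ell$, then Lemma \ref{lem:mono} applies. This covers $\PGU_3(2)$. Otherwise the centraliser of $\bar x$ is a torus of order $\gamma=(q^\ell-\ep)/(q-\ep)$, and its non-trivial elements have centralisers of odd order. Also $|X\cdot X|\le|L|\le\gamma d$. We use Lemma \ref{lem:count} and Remark \ref{obs:count}(b).

For $\ell=3$ we have $d=q^3(q-\ep)(q^2-1)$ and $t\le q^2\gamma$. So $d>73\gamma+2t$, except in the two groups of Lemma \ref{lem:sl3}.

For $\ell\ge5$ we have $\gamma\le2q^{\ell-1}$, $d\ge q^{\ell^2-\ell}/4$ and, by \cite{FG}, $k\le27.2\,q^{\ell-1}$. Hence $t\le6q^{(\ell^2+\ell-2)/2}$, and the inequality holds again.
\end{proof}

\begin{lema}\label{lem:diag}
Let $q\ge3$ and let $x$ induce a non-trivial element $\diag(a,b,c)$ of $\PGL_3^\ep(q)$, taken in an orthonormal basis if $\ep=-1$. Then $X$ collapses.
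\end{lema}
\begin{proof}
Assume $a\neq b$ and put $\bar x'=\diag(b,a,c)$. If $\ep=1$, apply Lemma \ref{lem:C} to $\bar x$, $\bar x'$ and a root subgroup.

Let $\ep=-1$, and let $L_0=\SU_2(q)$ act on the first two coordinates. Suppose that $\bar x$ is an involution. For $q\ge5$, $\bar x$ and $\bar x'$ act in the same way on $L_0$ and invert an element of odd order $>1$, so Lemma \ref{lem:C} applies. For $q=3$ the class meets $\PSL_2(7)<\PSU_3(3)$, and Lemma \ref{lem:pgl2}(c) applies.

Otherwise we may assume $a\ne\pm b$. For $q\ge5$, Lemma \ref{lem:pgl2} applies to $L_0$. So let $q\in\{3,4\}$. If $a,b,c$ are distinct, then $\bar x$ and $\diag(a,c,b)$ lie in different cosets of $L_0$, since $b^3\neq c^3$. The $L_0$-class of $\bar x$ is connected, of size $6$ or $12$, and does not commute with $\diag(a,c,b)$. This gives type C.

In the remaining case, $X$ is the set of pseudo-reflections $R_u$ along unit vectors $u$, with a given eigenvalue $\eta\ne\pm1$. Put $\nu=2-\eta-\eta^{-1}$, which is not $0$ or $1$. Choose $t_1,t_2\in\F_q\setminus\{0,1\}$ with $t_1+t_2=1$. Let $v=(v_1,v_2,v_3)$ be a unit vector with $v_i^{q+1}=t_i/\nu$ for $i=1,2$; then $v_3\ne0$. Put $w=(v_2^q,-v_1^q,0)$. The product $h=R_{e_1}R_{e_2}R_v$ is a scalar multiple of $R_{e_3}^{-1}R_v$. The latter fixes $w$, and on $w^\perp$ it has determinant $1$ and trace $2-t_1-t_2=1$.

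Let $H$ be the stabiliser of $\langle w\rangle$. The $H$-invariant $\nu(u,w)^{q+1}$ of $R_u$ takes the values $t_2$, $t_1$, $0$ on $R_{e_1}$, $R_{e_2}$, $R_v$. On both elements $R_{e_i}\trid R_v$ it takes the value $t_1t_2$, which differs from these three. By Corollary \ref{cor:triple} and Remark \ref{obs:triple}, $h^H$ does not collapse. But $h^H$ maps onto the class of elements of order $3$ in $\PGL_2(q)$, which is of type C.
\end{proof}

\section{Classes with large centralisers}\label{sec:large}
The classes in this section have only Hurwitz orbits of length at most $3$ on pairs. They need a different construction.

\begin{lema}\label{lem:ds}
Let $V$ be a finite simple module over $G$ with support $X$, $\dim V_x=1$ and $\kappa=-1$. Put $H=C_G(x)$, and suppose that $Z=(X\cap H)\setminus\{x\}$ is connected with $|Z|\ge5$. Let $Y\ni x$ be a connected subrack with $|Y|>1$ that meets $H$, and each of its other $H$-conjugates, only in $x$. Then $\langle Z\rangle'$ permutes the $H$-conjugates of $Y$ through a $p$-group (trivially, if $p=0$).
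\end{lema}
\begin{proof}
Let $v$ span $V_x$, so that $v^2=0$, and put $B=\toba(V)$. The skew-derivations show that $vb=0$ implies $b\in vB$, and that $bv=0$ implies $b\in Bv$. Hence
\[N=\{b:vbv=0\}=\{b:bv\in vB\}=\{b:vb\in Bv\}\]
is a subalgebra, and $I=vB+Bv$ is an ideal of $N$. Put $\overline N=N/I$. By Lemma \ref{lem:link}(b), $c^2=\id$ on $V_x\otimes V_Z$, so $V_Z\subseteq\overline N$.

The degrees occurring in $\overline N$ lie in $H$. Indeed, let $b$ have degree $g\notin H$ and $bv\in vB$. Apply $(\psi\otimes\id)\Delta$, where $\psi$ is dual to $V_{g\trid x}$. This operator preserves $vB$, and we obtain $b\in I$.

We have $B=B_Y\oplus J$, where $B_Y=\toba(V_Y)$ and $J$ is the ideal generated by $V_{X\setminus Y}$. Thus $B_Y$ contributes a summand $\overline N_Y$ to $\overline N$. We claim that it is not concentrated in degree $0$. The algebra $B_Y$ is Frobenius, and the group degree of its top element $\Lambda$ is central in $\langle Y\rangle$. So the Nakayama automorphism preserves $\kk v$, and therefore $\Lambda\notin vB_Yv$. Writing $\Lambda=vw$, we get $w\in N\setminus I$, as claimed.

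Let $E_Y$ be the non-zero component of $\overline N_Y$ of least positive degree $n$; then $n\ge2$. The sum $E$ of the spaces $E_{Y'}$ over the $H$-conjugates $Y'$ of $Y$ is direct, and it is a module over $H$. We show that $V_Z\oplus E$ is finite. The lemma then follows from Lemma \ref{lem:link}(b).

We use Lemma \ref{lem:der}. The skew-derivations given by $V_Z^*$ descend to $\overline N$ and kill $E$. Now let $\phi\in E_Y^*$ have degree $h$. Extend it to a homogeneous functional on $B$ that vanishes on $I+J$, and put $D=\partial_\phi$. Then $D(vb)=vD(b)$ and $D(bv)=D(b)(h\cdot v)$. So $D$ descends to $\overline N$, where it kills $V_Z$ and restricts to $\phi$ on $E$. It remains to prove \eqref{eq:leib} modulo $I$ for $a,b\in N$.

Put $C=B/(vB+J)$. The homology of right multiplication by $v$ on $C$ is $\overline N_Y$. So, as a graded right $\kk[v]/(v^2)$-module, $C=\kk\oplus P\oplus C'$, where $P$ is free on generators of degrees $1,\dots,n-1$ and $C'$ lies in degrees $\ge n$. Note that $\phi(P)=0$.

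The space $B\otimes C$ is a right module over the braided tensor product $B\otimes B$. Write the image of $\Delta(a)$ in it as $a\otimes1+\delta+\delta'$, according to the decomposition of $C$. With $\mu=\id\otimes\phi$ we have $\mu(\delta')=D(a)$ and
\[D(ab)=aD(b)+\mu(\delta\Delta(b))+D(a)(h\cdot b).\]
Since $av\in vB$, we have $\delta\Delta(v)\in vB\otimes P$. Right multiplication by $\Delta(v)$ is exact on $(B/vB)\otimes P$, as one sees by filtering by the degree of the first factor. Hence $\delta\in m\Delta(v)+vB\otimes P$ for some $m$. Write $vb=b'v$. Then, modulo $vB$,
\[\mu(\delta\Delta(b))\equiv\mu(m\Delta(b')\Delta(v))=\mu(m\Delta(b'))(h\cdot v)\in Bv.\qedhere\]
\end{proof}

\begin{prop}\label{prop:large}
The following classes collapse:
\begin{enumerate}[label=\rm(\alph*),leftmargin=*]
\item the transpositions in $\Sy_6$;
\item the transvections in $\PSp_{2n}(3)$, $n\ge2$, and the pseudo-reflections of order $3$ in $\PSU_n(2)$, $n\ge4$.
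\end{enumerate}
\end{prop}
\begin{proof}
In each case the set $Z$ of Lemma \ref{lem:ds} is connected, $|Z|\ge6$, and $C_G(x)=\langle Z,x\rangle$. So $\dim V_x=1$ by Lemma \ref{lem:link}(b).

(a) We have $\kappa=-1$, by Lemma \ref{lem:inv} if $p\neq2$. Let $Y$ consist of the transpositions of a subgroup $\Sy_3$ containing $x$. Then $\langle Z\rangle'=\A_4$ permutes the four conjugates of $Y$ faithfully, against Lemma \ref{lem:ds}.

(b) Here $C_G(x)=\langle Z\rangle$, and some element of $G$ swaps $x$ with an element of $Z$. So the scalar in Lemma \ref{lem:link}(b) satisfies $\omega=\omega^{-1}$ and $\omega^3=1$. Hence $V$ is the permutation module. Since $\PSU_4(2)\simeq\PSp_4(3)$, passing to a subrack we may assume $G=\PSp_4(3)$.

If $p=2$, let $Y$ consist of the four elements of $X$ in a hyperbolic plane through the centre of $x$. Then $\langle Z\rangle'$ is transitive on the nine conjugates of $Y$, against Lemma \ref{lem:ds}.

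Let $p\ne2$. A point stabiliser $3^{1+2}{:}\SL_2(3)$ contains twelve non-central elements of $X$. They map three-to-one onto a class of four transvections of $\SL_2(3)$. Among the twelve, choose $x$ and $y\ne y'$ with $\bar y=\bar y'\ne\bar x$. Then $y$ and $y'$ commute, and $(y,x)$ and $(y',x)$ have Hurwitz orbits of length $3$. The element $\bar h=\bar y^2\bar x$ has order $4$, and $\bar x$ is not in the $\langle\bar h\rangle$-orbit of $\bar y$. Let $H$ and $A$ be the preimages of $\langle\bar h\rangle$ and of this orbit.

Corollary \ref{cor:odd}, applied to $(y,y,x)$ and $(y,y',x)$, gives a finite module $M\oplus N$ over $H$. Both supports map onto the same connected class of size $9$ in $3^2{:}4$. A minimal subrack of $\supp M$ mapping onto that class is connected. This contradicts Lemma \ref{lem:link}(a).
\end{proof}

\section{Groups of Lie type}\label{sec:lie}
Let $G$ be a simple group of Lie type over $\F_q$. We leave out the Tits group and the groups $\A_5$, $\A_6$, $\A_8$, which are treated in Section \ref{sec:end}. The groups $G_2(2)'$ and ${}^2G_2(3)'$ are viewed as $\PSU_3(3)$ and $\PSL_2(8)$. Let $X=x^G$ with $x\ne1$.

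\subsection{Classes that are not semisimple}
By \cite[Theorem 1.1 and Table 1]{ACG5}, \cite{ACG1} and \cite{CC}, such a class is of type C, D or F, except possibly for the unipotent classes listed below.

\begin{itemize}[leftmargin=*]
\item \emph{Unipotent classes of $\PSL_2(q)$, and involutions of ${}^2B_2(q)$.} See Lemmata \ref{lem:rank1inv} and \ref{lem:unip}.
\item \emph{Elements of order $4$ in $\PSL_3(2)\simeq\PSL_2(7)$.} See Lemma \ref{lem:pgl2}(a).
\item \emph{Elements of order $3$ in ${}^2G_2(q)$.} Each of the three classes meets $\PSL_2(q)$ or $\PSL_2(8)$. So Lemma \ref{lem:unip} or Lemma \ref{lem:pgl2}(b) applies.
\item \emph{Transvections in $\PSp_{2n}(q)$ and $\PSU_n(q)$ for $q$ even, and their images under the graph automorphism of $\Sp_4(q)$.} These classes contain the involutions of $\SL_2(q)$ if $q\ge4$, and the transpositions of $\Sp_4(2)\simeq\Sy_6$ if $q=2$.
\item \emph{Transvections in $\PSp_{2n}(q)$, $n\ge2$, $q$ odd.} For $q=3$ see Proposition \ref{prop:large}. Let $q\ge5$ and $x\in\SL_2(q)$. In $G$, the central involution $z$ of this $\SL_2(q)$ lies in the complementary $\Sp_{2n-2}(q)$. That group is perfect and is generated by a connected subrack of $X$. By Lemma \ref{lem:link}(b), $z$ is unipotent on $V_x$. So $z$ acts trivially on a simple module over $\SL_2(q)$ inside $V$ whose support contains $x$. This module descends to $\PSL_2(q)$, and Lemma \ref{lem:unip} applies.
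\end{itemize}

\subsection{Elliptic classes}
An elliptic element is regular semisimple, by the Borel--Tits theorem. For $\PSL_2(q)$ we have Lemma \ref{lem:pgl2}. For the other classical groups, let $\tilde x$ be a lift of $x$ acting on the natural module.

In $\SL_n(q)$, $\tilde x$ is irreducible. If an odd prime $\ell$ divides $n$, then $\tilde x\in\GL_\ell(q^{n/\ell})$ and Lemma \ref{lem:cox} applies. Otherwise $\tilde x\in\GL_2(Q)$, where $Q=q^{n/2}\ge9$ is a square. As $\det\tilde x=1$, $x$ induces an elliptic element of $\PSL_2(Q)$, and Lemma \ref{lem:pgl2} applies.

In the other groups the natural module is an orthogonal sum of anisotropic eigenspaces and of pairwise non-isomorphic irreducible non-degenerate summands. Consider a summand of largest dimension.

\begin{itemize}[leftmargin=*]
\item \emph{Unitary groups.} Its dimension $m$ is odd. If $m>1$, use $\GU_\ell(q^{m/\ell})$ for a prime $\ell\mid m$, and Lemma \ref{lem:cox}. If $m=1$, then $q\geq3$ and Lemma \ref{lem:diag} applies.
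\item \emph{Symplectic groups.} If its dimension is $2m$, then $x$ induces an elliptic element of $\PSL_2(q^m)$, and $q^m\ge4$.
\item \emph{Orthogonal groups of dimension $\ge7$.} Let its dimension be $2m$. If $m>1$ is odd, use $\GU_\ell(q^{m/\ell})$ as above. If $m$ is even, $x$ induces an elliptic element of $\Omega_4^-(q^{m/2})\simeq\PSL_2(q^m)$. If $m=1$, then $\tilde x$ acts on three anisotropic planes as a diagonal element of $\GU_3(q)$ with distinct eigenvalues. Then $q\ge3$ and Lemma \ref{lem:diag} applies.
\end{itemize}

Lemma \ref{lem:pgl2} settles the cases that lead to $\PSL_2(q^m)$, unless $q^m=4$. Then $G$ is $\Sp_4(4)$, $\Sp_6(2)$ or $\Omega_8^-(2)$, and $x$ is real. Write $x=ab$, where $b\in L\simeq\A_5$ has order $5$ and $a$ has odd order and centralises $L$. If $a=1$, use Lemma \ref{lem:unip}. Otherwise $ab^L\cup a^{-1}b^L\subseteq X$ is of type C.

Let $G$ be exceptional, with ambient algebraic group of rank $r$. Put $q_0=\sqrt q$ for the Ree groups and $q_0=q$ otherwise. Then $|C_G(x)|\le\gamma=(q_0+1)^r$, and $G$ has at most $27.2\,q_0^r$ classes \cite{FG}. The order formulae give the inequality of Remark \ref{obs:count}(a), except for $G_2(3)$, ${}^3D_4(2)$ and the Suzuki groups. For the first two it holds with the true class numbers $23$ and $35$. For ${}^2B_2(q)$, Remark \ref{obs:count}(b) gives $t=(q^2+1)(q-1)$. With $\gamma=q+\sqrt{2q}+1$ we have $d\ge q^2(q-1)(q-\sqrt{2q}+1)>73\gamma+2t$ for $q\ge8$.

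\subsection{The remaining semisimple classes}\label{sub:rest}
Now $x$ lies in a proper parabolic subgroup, and it acts non-trivially on the unipotent radical. By Lemma \ref{lem:C}:
\begin{equation}\label{eq:qr}
\text{if $x$ is conjugate to a power $x^j\ne x$, then $X$ is of type C.}
\end{equation}
If $-1$ is in the Weyl group, then $x$ is real. In the other types, namely $A_{n-1}^\ep$ $(n\ge3)$, $D_n^\ep$ ($n$ odd) and $E_6^\ep$, $x$ is conjugate to $x^{\ep q}$; see \cite[\S\S2.5, 2.6]{ACG5} and \cite{CC}. So we may assume that $x$ is an involution, or that $G$ is of one of the latter types, $x^{q-\ep}=1$ and $x$ is not real. The involutions of $\PSL_2(q)$ are covered by Lemma \ref{lem:pgl2}(c).

\subsubsection*{Linear and unitary groups}
Here $\tilde x^{q-\ep}$ is a scalar, say of order $b$.

Let $b=1$, so that $\tilde x$ is diagonal. For $q\ge3$ use Lemma \ref{lem:diag}. For $q=2$, either $x$ is a pseudo-reflection and Proposition \ref{prop:large} applies, or on some four coordinates the eigenvalues have multiplicities $(2,2)$ or $(2,1,1)$. The induced element of $\PGU_4(2)$ is then real and not elliptic, so \eqref{eq:qr} gives type C.

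If $b>1$, then $\tilde x$ is conjugate to a sum $m_1\oplus m_2\oplus\cdots$ of monomial $b$-cycles. For $b\ge3$, Lemma \ref{lem:mono} applies to $m_1$. For $b=2$, the conjugate $(-m_1)\oplus m_2\oplus\cdots$ commutes with $\tilde x$. Both induce the same involution on the group $\SL_2^\ep(q)$ of the first summand. Unless $(q,\ep)=(3,1)$, this involution inverts an element of odd order $>1$, and Lemma \ref{lem:C} applies.

In the excepted case, $m_1\oplus m_2$ squares to $-1$. It is conjugate to both $m\otimes s$ and $m'\otimes s$, where $m,m'$ generate the quaternion subgroup of $\SL_2(3)$ and $s=\diag(1,-1)$. These two commute in $\PGL_4(3)$, and both invert $1\otimes\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Lemma \ref{lem:C} applies again.

\subsubsection*{Symplectic and orthogonal groups}
We regard $\PSp_4(q)$ as $\Omega_5(q)$.

Suppose first that $x$ is not an involution. Then $G=\mathrm P\Omega_{2n}^\ep(q)$ with $n$ odd, and $\pm1$ are not eigenvalues of $\tilde x$, since $x$ is not real. If $\tilde x^{q-\ep}=-1$, then $-1\in\Omega_{2n}^\ep(q)$ and so $4\mid q-\ep$. The eigenvalues then fall into quadruples $\{\pm\lambda^{\pm1}\}$, which is impossible. Thus $\tilde x^{q-\ep}=1$, and $\tilde x$ acts on $n$ planes as a diagonal element of $\GL_n^\ep(q)$. On each plane we may choose either of the two eigenvalues as the diagonal entry. So $x$ induces a non-trivial diagonal element of $\PGL_3^\ep(q)$ and, if $q=2$, the element $\diag(\omega,\omega,\omega^2,\omega^2)$ of $\PGU_4(2)$, where $\omega$ has order $3$. We conclude as above.

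The same argument, with $\ep\equiv q\bmod4$, deals with the involutions such that $\tilde x^2=-1$. If $\tilde x^2=1$ in $\Sp_{2n}(q)$, $n\ge3$, then $x$ induces a non-trivial diagonal element of $\PGL_3(q)$.

There remain the involutions with $\tilde x^2=1$ in $\Omega_N^\pm(q)$, $N\ge5$. Write $r_v$ for the reflection along $v$. Suppose that the eigenspaces $W$ and $W'$ have dimensions $\ge3$ and $\ge2$. Choose an isotropic $w\in W$, $w\neq0$, and a non-isotropic $w_1\in W\cap w^\perp$. Choose $v_1\in W'$ with the same norm as $w_1$, and a non-zero $v\in W'\cap v_1^\perp$. Then $\tilde xr_{v_1}r_{w_1}$ commutes with $\tilde x$ and is conjugate to it. The conjugacy holds in $\Omega_N^\pm(q)$, because $\tilde x$ commutes with reflections of both norm classes. Both elements invert the Eichler transformation defined by $w$ and $v$, so Lemma \ref{lem:C} applies.

Finally let $x=-r_v$, with $N$ odd. Let the $e_i$ be orthogonal vectors whose norm is half that of $v$. If $N\ge7$, the elements $-r_{e_i-e_j}\in X$, $1\le i<j\le6$, are the transpositions of an $\Sy_6$. If $N=5$ and $q=3$, then $x$ is unipotent in $\PSU_4(2)$, a case already treated.

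If $N=5$ and $q\ge5$, take $e_1,e_2,e_3\in v^\perp$. The six elements $-r_{e_i\pm e_j}$ form a connected rack $Z$, and $z=r_{e_1}r_{e_2}$ lies in $\langle Z\rangle'$. So $z$ is unipotent on $V_x$, by Lemma \ref{lem:link}(b). Moreover $xz$ is an involution of $L=\Omega(\langle e_1,e_2\rangle^\perp)\simeq\PSL_2(q)$, and $z$ centralises $L$. Therefore a simple module with support $x^L$ inside $V$ descends to $L$. This contradicts Lemma \ref{lem:pgl2}(c) or, for $q=5$, Lemma \ref{lem:rank1inv}.

\subsubsection*{Exceptional groups}
The unique class of involutions of ${}^3D_4(q)$ meets $G_2(q)$, and that of ${}^2G_2(q)$ meets $\PSL_2(q)$. In the other types, let $\tilde x$ be a lift of $x$ to the simply connected group. If $x$ is an involution, then $\tilde x^{q-\ep}=1$ for a suitable lift. Here $\ep\equiv q\bmod4$ in type $E_7$, and $\ep=1$ in types $G_2$, $F_4$ and $E_8$.

Suppose that $\tilde x^{q-\ep}=1$. Its centraliser is connected, so $\tilde x$ lies in a maximal torus on which the Steinberg endomorphism $F$ is the $\ep q$-th power map. Some root with $\alpha(\tilde x)\ne1$ belongs to a subsystem subgroup of type $A_2$, and this subgroup is $F$-stable. If $q\ge3$, Lemma \ref{lem:diag} applies. If $q=2$, then $G={}^2E_6(2)$ and $x$ has order $3$. We then place $\alpha$ in a subsystem of type $D_4$. The induced element of $\Omega_8^+(2)$ is real and not regular, so \eqref{eq:qr} gives type C.

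Otherwise $G$ is of type $E_6^\ep$ and $\tilde x^{q-\ep}$ is central of order $3$. Let $t$ be a geometric conjugate of $\tilde x$ in a fixed maximal torus. Choose $w$ in the Weyl group such that $w(t)=t^{\ep q}$ and $w$ preserves a positive system of roots of the centraliser of $t$. Then $w^3$ fixes $t$ and preserves that system, so $w$ has order $3$. Hence $w$ is a product of Coxeter elements of orthogonal subsystems of type $A_2$. Since $w(t)\ne t$, the element $t$ is non-central on one of them. Now $\tilde x$ lies in a maximal torus on which $F$ acts as $\ep qw^{-1}$. So $x$ induces a non-trivial element of the torus of order $q^2+\ep q+1$ in $\PGL_3^\ep(q)$, and Lemma \ref{lem:cox} applies.

We have proved the main result of this section.

\begin{theorem}\label{thm:lie}
Every non-trivial conjugacy class of $G$ collapses.\qed
\end{theorem}

\section{Nichols algebras over the finite simple groups}\label{sec:end}
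\subsection{Alternating groups}
By \cite[Theorem 4.1]{AFGV1}, a non-trivial class of $\A_m$, $m\ge5$, is of type D unless its cycle type appears below.

\begin{itemize}[leftmargin=*]
\item $(1^n,3)$ and $(3^2)$. These classes are real and meet a subgroup $\A_4$.
\item $(1,2^2)$ and $(1^2,2^2)$. These contain the involutions of $\A_5\simeq\SL_2(4)$, so Lemma \ref{lem:rank1inv} applies.
\item $(2^4)$. This is the class of transvections of $\A_8\simeq\SL_4(2)$. It contains the involutions of $\PSL_2(7)$.
\item $(2^2,3)$. Such an element induces an elliptic element of order $6$ in $\Sy_5\simeq\PGL_2(5)$, so Lemma \ref{lem:pgl2}(a) applies.
\item $(\ell)$ and $(1,\ell)$, with $\ell\geq5$ prime. It is enough to consider $\A_\ell$. For $\ell=5,7$ use Lemma \ref{lem:unip}. For $\ell\ge11$ we have $d=(\ell-1)!/2$ and $\gamma=\ell$, and $t\le\sqrt{2^{\ell-1}\ell!}$ by Remark \ref{obs:count}(b). So Lemma \ref{lem:count} applies.
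\end{itemize}

\subsection{Sporadic groups and the Tits group}
By \cite{AFGV2} and \cite[Appendix]{FV}, the classes not known to be of type D are the following. The subgroups and centraliser orders that we use are in \cite{Atlas}.

\begin{itemize}[leftmargin=*]
\item 2A in $Fi_{22}$, $Fi_{23}$, $B$ and $Co_2$. These contain the transpositions of an $\Sy_6$. For $B$ one passes through $Fi_{23}$, and for $Co_2$ through $\PSU_6(2)$.
\item 2A in $J_2$. It contains the involutions of $\PSL_2(7)<\PSU_3(3)$.
\item 2A in the Tits group. The subgroup $5^2{:}4\A_4$ contains $5^2{:}D_8$. The two classes of reflections of the latter have size $10$ and centralise elements of order $5$. So they lie in 2A, which is of type C.
\item 3A in $J_2$, $Suz$ and $Co_1$. These classes are real. They meet the factor $\A_4$ of $\A_4\times\A_5$, $\A_4\times\PSL_3(4)$ and $\A_4\times G_2(4)$ respectively.
\item 8A and 8B in $M_{11}$. Here $x$ is conjugate to $x^3$ and acts faithfully on a subgroup $3^2$, so Lemma \ref{lem:C} applies.
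\item Elements of order $11$ in $M_{11}$ and $M_{12}$. These classes meet $\PSL_2(11)$.
\item Elements of order $15$ and $19$ in $J_1$. There are $1463$ involutions. For order $15$ we have $\gamma=15$, $d=11704$ and $t\le1463+14\cdot30$. For order $19$ we have $\gamma=19$, $d=9240$ and $t=1463$. Lemma \ref{lem:count} applies in both cases.
\item Elements of order $5$ and $19$ in $J_3$; $11$ in $M_{22}$, $HS$ and $McL$; $22$ in $Fi_{22}$; $23$ in $M_{23}$, $M_{24}$, $Co_2$ and $Co_3$; $29$ in $Ru$, $J_4$ and $Fi_{24}'$; $31$ in $O'N$; $37$ and $67$ in $Ly$; $43$ in $J_4$; $46$ and $47$ in $B$; and some classes of elements of order $\ge32$ in the Monster. In each case $|G|\ge9|C_G(x)|^3k$, where $k$ is the number of classes, so Remark \ref{obs:count}(a) applies.
\end{itemize}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:hopf}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
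By the classification of the finite simple groups, Theorem \ref{thm:lie} and the two preceding subsections cover all cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hopf}]
The infinitesimal braiding of $\mathcal H$ is finite. By Theorem \ref{thm:main} it is concentrated in degree $1\in G$. Hence, for $g\ne h$, every $(g,h)$-skew-primitive element is a multiple of $g-h$. So the link-indecomposable component $R$ of $1$ is a connected Hopf subalgebra, stable under conjugation by $G$. By \cite[Theorem 3.2]{Mo}, $\mathcal H=\bigoplus_{g\in G}Rg=R\#\kk G$. A finite-dimensional connected Hopf algebra is $\kk$ when $p=0$, and its dimension is a power of $p$ otherwise \cite{Ma}.
\end{proof}

\end{document}
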